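# A simple Maharam algebra, and ccc forcing without Cohen or random reals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct in ZFC an atomless Maharam algebra with no proper atomless complete subalgebra. It is a Borel ccc forcing that adds a minimal real, and hence adds neither a Cohen nor a random real. This answers Prikry's question negatively. There are continuum many such algebras, no two of which are isomorphic below any conditions. Consequently every basis for ccc forcing has size at least the continuum. We also prove that Talagrand's original Maharam algebra adds no random real.

## 1. Introduction

Prikry asked whether it is consistent that every atomless ccc forcing adds a Cohen real or a random real (see [17]). Equivalently, can these two forcings form a basis for all ccc forcings? The main previous results are the following.

* Błaszczyk and Shelah [2] proved that an atomless σ-centered forcing adding no Cohen real exists if and only if there is a nowhere dense ultrafilter. Shelah [14] proved that consistently there is no such ultrafilter. So the answer is positive for σ-centered forcing.
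* Shelah [13] proved that a Suslin ccc forcing that adds an unbounded real adds a Cohen real.
* Under the P-ideal dichotomy, every weakly distributive ccc complete Boolean algebra is a Maharam algebra (Balcar–Jech–Pazák [1], Veličković [17]). In ZFC, every atomless Suslin ccc forcing either adds a Cohen real below some condition or is equivalent to a Maharam algebra [17].
* Talagrand [16] constructed a Maharam algebra that is not a measure algebra. Perović and Veličković [10] constructed uncountably many non-isomorphic separable ones.

It remained possible that every atomless Maharam algebra adds a random real. For Talagrand's algebra this was asked by Farah and Veličković [4, Question 12], by Veličković [18, Question 3], and by Fremlin; see [12].

An atomless complete Boolean algebra is *simple* if it has no proper atomless complete subalgebra. Answering a question of McAloon, Jech and Shelah [8] constructed a simple algebra in ZFC. It comes from a variant of Sacks forcing and is not ccc. Ccc forcings adding minimal reals were known under additional hypotheses, for example Jensen's forcing in the constructible universe and the examples in [9].

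All results below are theorems of ZFC. We write $\mathfrak B|b$ for the algebra of elements below $b$.

**Theorem A.** *For every infinite $L\subseteq\omega$ there is an atomless separable Maharam algebra $\mathfrak B_L$ with the following properties.*

1. *$\mathfrak B_L$ is simple.*
2. *If $L\triangle L'$ is infinite, then $\mathfrak B_L|b\not\cong\mathfrak B_{L'}|b'$ for all nonzero $b,b'$.*

**Corollary B.**

1. *Each $\mathfrak B_L$ is rigid. As a forcing it is Borel, $\omega^\omega$-bounding, and σ-$n$-linked for every $n$.*
2. *$\mathfrak B_L$ adds a minimal real: the extension $V[G]$ is generated by a new real, and every set of ordinals $X\in V[G]\setminus V$ satisfies $V[X]=V[G]$.*
3. *No condition of $\mathfrak B_L$ adds a Cohen real or a random real.*
4. *Let $\mathcal K$ be a family of atomless ccc forcings. Suppose that every atomless separable Maharam algebra adds, below some condition, a generic filter for a member of $\mathcal K$. Then $|\mathcal K|\ge 2^{\aleph_0}$.*

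Part 3 answers Prikry's question. Part 4 shows that no list of fewer than continuum many forcings can replace Cohen and random forcing. Parts 1 and 2 answer the question, usually attributed to Judah, whether a Suslin ccc forcing can add a minimal real (cf. the problems in [15]).

By a separate argument we settle the question about Talagrand's example.

**Theorem C.** *No condition of Talagrand's Maharam algebra adds a random real.*

**Sources of the method.** Our construction descends from Talagrand's. Sets with holes at many successive places, and the selection argument in Proposition 3.2, are due to Roberts [11]. Requiring the holes to be large is due to Farah [3]. The hierarchy of weighted sets and the compactness argument in Lemma 4.1 come from [16]. Attaching rapidly growing parameters to the nodes of a tree follows [8].

The main change in the construction is that the required size of a hole grows very fast with its level. This considerably shortens the proofs of nontriviality and exhaustivity, which we give in full. It also lets us produce, inside an arbitrary atomless complete subalgebra, elements that are large at one scale and small at a slightly higher scale. That argument, in Section 5, gives simplicity.

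## 2. Preliminaries

A *submeasure* on a Boolean algebra is a monotone subadditive function $\nu$ into $[0,\infty)$ with $\nu(0)=0$. It is *exhaustive* if it tends to $0$ along every disjoint sequence. It is *diffuse* if for every $\varepsilon>0$ there is a finite partition of $1$ into elements of submeasure less than $\varepsilon$.

A *Maharam algebra* is a complete Boolean algebra with a strictly positive submeasure $\nu$ such that $x_n\downarrow0$ implies $\nu(x_n)\to0$. We use the following standard facts [5, §§392–393].

* A Maharam algebra is ccc and weakly distributive. Its submeasure is exhaustive and countably subadditive.
* Let $\nu$ be a submeasure on a Boolean algebra. The completion under the pseudometric $\nu(x\triangle y)$ is a Boolean algebra with uniformly continuous operations, and $\nu$ extends to a strictly positive submeasure on it. If $\nu$ is exhaustive, the completion with this submeasure is a Maharam algebra.

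All Boolean homomorphisms preserve $1$.

**Lemma 2.1.** *Let $(\mathfrak B,\nu)$ be a Maharam algebra.*

(a) *Complete subalgebras of $\mathfrak B$ are metrically closed.*

(b) *If $(\mathfrak A,\mu)$ is a Maharam algebra and $\theta:\mathfrak A\to\mathfrak B|b$ is a complete homomorphism, then $\nu(\theta x)\to0$ as $\mu(x)\to0$.*

(c) *The restriction of $\nu$ to an atomless complete subalgebra is diffuse.*

*Proof.* If $\sum_n\nu(x_n\triangle x)<\infty$, then $x=\bigwedge_m\bigvee_{n\ge m}x_n$. This gives (a).

If (b) fails, choose $x_n$ with $\mu(x_n)<2^{-n}$ and $\nu(\theta x_n)\ge\varepsilon>0$. The elements $\bigvee_{n\ge m}x_n$ decrease to $0$. So do their images, which all have submeasure at least $\varepsilon$. This is impossible.

For (c), exhaustivity implies that the elements of submeasure less than $\varepsilon$ are order-dense in the subalgebra. A maximal antichain of such elements is countable and has supremum $1$. Some tail of it has a supremum of submeasure less than $\varepsilon$. ∎

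The next lemma is a form of consensus halving. Its proof is the usual Borsuk–Ulam argument, as in Hobby and Rice [6].

**Lemma 2.2 (halving).** *Let $\psi_1,\dots,\psi_r$ be diffuse submeasures on a Boolean algebra. There is an element $x$ such that, for all $i$,*
$$\psi_i(x)\ge\tfrac13\psi_i(1)\qquad\text{and}\qquad\psi_i(1\setminus x)\ge\tfrac13\psi_i(1).$$

*Proof.* We may assume that $r\ge1$ and that all $\psi_i(1)$ are positive. Choose a partition $e_1,\dots,e_n$ of $1$ with $\psi_i(e_j)\le\psi_i(1)/(6r)$ for all $i,j$.

For $t\in[0,1]^n$, let $x_t$ be the random union that includes each $e_j$ independently with probability $t_j$. Put $F_i(t)=\mathbb E\,\psi_i(x_t)$. This function is continuous, and subadditivity gives $F_i(t)+F_i(\mathbf 1-t)\ge\psi_i(1)$.

For $u=(u_0,\dots,u_r)$ in the unit sphere $S^r$, divide $[0,n]$ into consecutive intervals of lengths $nu_0^2,\dots,nu_r^2$. Let $t_j(u)$ be the length of the part of $[j-1,j]$ covered by the intervals with $u_l>0$. Then $t(u)$ is continuous in $u$, and $t(-u)=\mathbf 1-t(u)$. At most $r$ coordinates of $t(u)$ lie strictly between $0$ and $1$.

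By the Borsuk–Ulam theorem, some $t=t(u)$ satisfies $F_i(t)=F_i(\mathbf 1-t)$ for every $i$. Both numbers are then at least $\psi_i(1)/2$. Put $x=\bigvee\{e_j:t_j=1\}$. We have $\psi_i(x)\ge F_i(t)-\psi_i(1)/6$ and $\psi_i(1\setminus x)\ge F_i(\mathbf 1-t)$. ∎

## 3. The construction

Let $\mathcal C$ be the clopen algebra of $2^\omega$, and let $\mathcal C_n$ consist of the sets depending only on the first $n$ coordinates. Write $[a]$ for the cylinder determined by $a\in2^{<\omega}$. Enumerate $2^{<\omega}$ as $s_0,s_1,\dots$, first by length and then lexicographically. Set
$$M_0=8,\qquad N_k=M_k^4,\qquad M_{k+1}=4^{N_k}.$$
We use the following consequences:
$$6M_k^3\le N_k,\qquad 6N_k<3^{N_k}N_k<M_{k+1},\qquad \sum_{j\ge k}\frac1{M_j}\le\frac2{M_k},\qquad \frac{N_k}{M_{k+1}}\to0. \tag{1}$$

Fix an infinite $L\subseteq\omega$. A *level*, or *$L$-level*, is an integer $k$ with $|s_k|\in L$.

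**Definition 3.1.** We define $k$-windows and traps of level $k$ simultaneously for all levels $k$.

A *trap of level $k$* is a sequence $\tau=\langle(m_i,n_i,H_i):1\le i\le d\rangle$ of $k$-windows such that $2\le d\le N_k$ and $n_i\le m_{i+1}$ for $i<d$. The level is part of the data. The *body* and the *weight* of $\tau$ are
$$B(\tau)=[s_k]\setminus\bigcup_{i\le d}H_i,\qquad w(\tau)=M_k^3/d.$$
The trap *lives in* an interval if that interval contains $[m_1,n_d]$. A family of traps *covers* a set if the union of its bodies contains that set. The weight of a family is the sum of the weights of its members.

A *$k$-window* is a triple $(m,n,H)$, with $|s_k|\le m<n$ and $H\in\mathcal C_n$, satisfying:

> For every $a\in2^m$ extending $s_k$, the set $H\cap[a]$ is not covered by any finite family of weight at most $N_k$ consisting of traps of levels $>k$ that live in $[m,n]$.

This is a legitimate recursion on $n-m$. Indeed, a trap living in $[m,n]$ has at least two windows, so each of its windows is shorter than $[m,n]$.

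Three observations will be used repeatedly.

* A trap of level $k$ has weight at least $1/M_k$, with equality when it has $N_k$ windows.
* Only finitely many traps live in $[0,n]$, and their bodies belong to $\mathcal C_n$.
* Any subsequence of a trap with at least two windows is a trap of the same level, whose body contains the original body. We call it a *subtrap*.

**Proposition 3.2.** *Let $k\in\omega$ and $a\in2^m$. Let $\mathcal F$ be a finite family of traps of levels $\ge k$ living in $[m,\infty)$. If $w(\mathcal F)\le M_k$, then $\mathcal F$ does not cover $[a]$.*

*Proof.* We use induction on $|\mathcal F|$, for all $k$ and $a$ at once. The empty case is trivial. By increasing $k$, we may assume that $k$ is the least level occurring in $\mathcal F$.

Suppose $\mathcal F$ has $r\ge1$ traps of level $k$. Their weights lie between $1/M_k$ and $M_k$, with sum at most $M_k$. Thus $r\le M_k^2$, and each of them has at least $M_k^2\ge r$ windows.

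We select one window from each of these traps. At step $i$, choose an unused trap whose $i$-th window has the least right endpoint, and select that window. The window selected at step $i+1$ begins no earlier than the end of the $i$-th window of its own trap. Hence it begins no earlier than the end of the window selected at step $i$.

Choose $n$ so that all members of $\mathcal F$ live in $[m,n]$. The endpoints of the selected windows give a subdivision
$$m=t_0\le t_1\le\dots\le t_q=n,\qquad q=2r+1\le3M_k^2,$$
in which the selected windows occupy the intervals $[t_{2i-1},t_{2i}]$.

Let $\tau\in\mathcal F$ have level $j>k$. It has $d\ge M_j^3/M_k\ge4q$ windows. Fewer than $q$ of them contain a subdivision point in their interior. Therefore some interval $[t_{i-1},t_i]$ contains at least $d/(2q)\ge2$ of them. These form a subtrap of weight at most $2q\,w(\tau)$, which we assign to that interval.

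Let $\mathcal F_i$ be the family of subtraps assigned to $[t_{i-1},t_i]$. Then $|\mathcal F_i|<|\mathcal F|$, and
$$w(\mathcal F_i)\le2qM_k\le6M_k^3\le N_k<M_{k+1}.$$

We construct $a=a_0\subseteq a_1\subseteq\dots\subseteq a_q$, with $|a_i|=t_i$, so that $[a_i]$ misses all bodies from $\mathcal F_i$. These bodies belong to $\mathcal C_{t_i}$. There are two cases.

* Suppose $(t_{i-1},t_i,H)$ is a selected window and $a_{i-1}$ extends $s_k$. By the definition of a window, $\mathcal F_i$ does not cover $H\cap[a_{i-1}]$. We can therefore choose $a_i$ as required, with $[a_i]\subseteq H$ in addition.
* Otherwise, the induction hypothesis says that $\mathcal F_i$ does not cover $[a_{i-1}]$. This again gives $a_i$.

Now $[a_q]$ misses the body of every member of $\mathcal F$ of level $>k$. Consider a member of level $k$, with selected window $(t_{i-1},t_i,H)$. Either $[a_i]\subseteq H$, or $a_{i-1}$ does not extend $s_k$. In the latter case $[a_{i-1}]\cap[s_k]=\emptyset$, because $t_{i-1}\ge|s_k|$. So $[a_q]$ misses this body too. ∎

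For $k\in\omega$, $a\in2^{<\omega}$ and $E\in\mathcal C$, let $\varphi_{k,a}(E)$ be the infimum of the weights of the finite families that cover $E\cap[a]$ and consist of traps of levels $\ge k$ living in $[|a|,\infty)$. Put
$$\nu=\nu_L=\varphi_{0,\emptyset}.$$

**Lemma 3.3.**

(a) *Each $\varphi_{k,a}$ is a finite-valued diffuse submeasure, and $\varphi_{k,a}(2^\omega)=\varphi_{k,a}([a])\ge M_k$.*

(b) *For each $k,a$ there is $\delta>0$ such that $\nu(E)<\delta$ implies $\varphi_{k,a}(E)\le2\nu(E)$.*

*Proof.* (a) Monotonicity and subadditivity are clear. The lower bound is Proposition 3.2.

Given $z\in2^\omega$, there are arbitrarily large levels $j\ge k$ with $s_j\subseteq z$. For $i\ge\max(|a|,|s_j|)$, the triple
$$(i,\ i+1,\ \{y:y(i)\ne z(i)\})$$
is a $j$-window, since no trap lives in $[i,i+1]$. Any $N_j$ consecutive such windows form a trap of weight $1/M_j$ whose body is a neighbourhood of $z$. Compactness gives finiteness and diffuseness.

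(b) Choose $j\ge k$ with $M_j\ge2|a|+4$, and let $\delta=1/M_j$. In a family of weight less than $\delta$, every trap has level $>j$ and has at least $2|a|+4$ windows. At most $|a|$ of these begin before $|a|$. Deleting them at most doubles the weight. ∎

Let $\mathfrak B=\mathfrak B_L$ be the metric completion of $(\mathcal C,\nu)$. We use the same notation for a clopen set and its image in $\mathfrak B$. By Lemma 3.3(b), each $\varphi_{k,a}$ extends to a uniformly continuous submeasure on $\mathfrak B$.

For a nonempty finite set $P$ of levels, write
$$U_P=\bigcup_{k\in P}[s_k],\qquad \sigma_P=\sum_{k\in P}\frac1{M_k},\qquad N_P=N_{\max P},\qquad \ell_P=\max_{k\in P}|s_k|.$$
For $m\ge\ell_P$, call $h\in\mathfrak B$ *$(P,m)$-large* if
$$\varphi_{k+1,a}(h)>N_k\quad\text{whenever }k\in P\text{ and }s_k\subseteq a\in2^m.$$

The *$P$-game* has $N_P$ rounds. In round $i$, Player I names an integer $m_i\ge\ell_P$, and Player II replies with a $(P,m_i)$-large element $h_i$.

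**Lemma 3.4.** *Player I has a strategy in the $P$-game ensuring that*
$$\nu\Big(U_P\setminus\bigvee_i h_i\Big)\le2\sigma_P.$$

*Proof.* Start with $m_1=\ell_P$. Largeness is an open condition. So after $h_i$ is played, Player I can choose a clopen $(P,m_i)$-large set $H_i$ with $\nu(h_i\triangle H_i)\le\sigma_P/N_P$. He then chooses $m_{i+1}>m_i$ with $H_i\in\mathcal C_{m_{i+1}}$.

For every $k\in P$, each triple $(m_i,m_{i+1},H_i)$ is a $k$-window. The first $N_k$ of these form a trap of weight $1/M_k$. Hence $\nu(U_P\setminus\bigcup_iH_i)\le\sigma_P$. The approximations contribute at most another $\sigma_P$. ∎

In what follows, Player I always uses this strategy.

## 4. Exhaustivity

**Lemma 4.1.** *Let $(D_i)$ be a disjoint sequence in $\mathcal C$. Let $k\in\omega$, $a\in2^{<\omega}$ and $\eta>0$. There is a clopen $H\subseteq[a]$ such that*
$$\varphi_{k+1,a}(H)>N_k\qquad\text{and}\qquad\limsup_i\nu(D_i\cap H)\le\eta.$$

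*Proof.* Put $E_i=[a]\cap(D_0\cup\dots\cup D_i)$. If $\varphi_{k+1,a}(E_i)>N_k$ for some $i$, take $H=E_i$.

Otherwise, cover each $E_i$ by a finite family $\mathcal F_i$ of weight at most $2N_k$, consisting of traps of levels $>k$ living in $[|a|,\infty)$. Each $\tau\in\mathcal F_i$ has $d\ge M_{k+1}^3/(2N_k)\ge4$ windows. Let $\tau^-$ consist of the first $\lceil d/2\rceil$ windows, and let $\tau^+$ consist of the rest. Then
$$w(\tau^-)\le2w(\tau),\qquad w(\tau^+)\le3w(\tau).$$
For every $n$, either $\tau^-$ lives in $[0,n]$ or $\tau^+$ lives in $[n,\infty)$. Put $\mathcal G_i=\{\tau^-:\tau\in\mathcal F_i\}$.

*Claim.* If $l\le i$, $n\ge|a|$ and $E_l\in\mathcal C_n$, then $E_l$ is covered by the members of $\mathcal G_i$ that live in $[0,n]$.

Suppose not. Then some $b\in2^n$ has $[b]\subseteq E_l$ with $[b]$ disjoint from all those bodies. Since $\mathcal F_i$ covers $[b]$, the traps $\tau^+$ that live in $[n,\infty)$ must cover $[b]$. Their levels exceed $k$, and their total weight is at most $6N_k<M_{k+1}$. This contradicts Proposition 3.2 and proves the claim.

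Only finitely many traps live in each $[0,n]$. So there is a subsequence along which, for every $n$, the set of members of $\mathcal G_i$ living in $[0,n]$ is eventually constant. Let $\mathcal G$ be the union of these eventual values. Then $w(\mathcal G)\le4N_k$. By the claim, every $E_l$ is covered by a finite subfamily of $\mathcal G$.

Choose a finite $\mathcal G'\subseteq\mathcal G$ with $w(\mathcal G\setminus\mathcal G')\le\eta$, and put
$$H=[a]\setminus\bigcup_{\tau\in\mathcal G'}B(\tau).$$
Then $\varphi_{k+1,a}(H)\ge M_{k+1}-4N_k>N_k$. Each $D_l\cap H$ is covered by a finite subfamily of $\mathcal G\setminus\mathcal G'$, so $\nu(D_l\cap H)\le\eta$. ∎

**Proposition 4.2.** *The submeasure $\nu$ is exhaustive on $\mathcal C$. Hence $\mathfrak B_L$ is a nontrivial atomless separable Maharam algebra.*

*Proof.* Let $(D_i)$ be disjoint and let $\varepsilon>0$. Choose $n\in L$ so large that $P=\{k:|s_k|=n\}$ has $\sigma_P\le\varepsilon$. Note that $U_P=2^\omega$.

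In the $P$-game, Player II answers a move $m$ as follows. For each $a\in2^m$, apply Lemma 4.1 with the unique $k\in P$ such that $s_k\subseteq a$, and with $\eta=2^{-m}\varepsilon/N_P$. Play the union $H$ of the resulting sets. It is $(P,m)$-large, and $\limsup_i\nu(D_i\cap H)\le\varepsilon/N_P$.

By Lemma 3.4, the $N_P$ answers cover $2^\omega$ except for a set of submeasure at most $2\varepsilon$. Therefore $\limsup_i\nu(D_i)\le3\varepsilon$.

So $\mathfrak B_L$ is a Maharam algebra. It is separable because $\mathcal C$ is countable. It is nontrivial and atomless by Lemma 3.3(a). ∎

## 5. Separation, and the proof of Theorem A

Let $L,L'\subseteq\omega$ be infinite, possibly equal. Primes denote objects constructed from $L'$. The sequences $s_k$, $M_k$ and $N_k$ are the same in both constructions.

Call a homomorphism $\pi:\mathfrak A\to\mathfrak B_L$ *diffuse* if $\nu\circ\pi$ is diffuse. In that case, by Lemma 3.3(b), every submeasure of the form
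$$x\mapsto\varphi_{k,a}(\pi(y\wedge x)),\qquad y\in\mathfrak A,$$
is diffuse on $\mathfrak A$.

**Proposition 5.1 (separation).** *Let $P$ be a nonempty finite set of $L$-levels, and let $Q$ be a nonempty finite set of $L'$-levels, with $\max P<\min Q$. Assume:*

> $(*)$ *If $k\in P$ and $j$ is an $L$-level with $k<j\le\max Q$, then $[s_j]\cap[s_k]=\emptyset$.*

*Let $\mathfrak A$ be any Boolean algebra, and let $\pi:\mathfrak A\to\mathfrak B_L$ and $\pi':\mathfrak A\to\mathfrak B_{L'}$ be diffuse homomorphisms. Then some $x\in\mathfrak A$ satisfies*
$$\nu(U_P\setminus\pi x)\le2\sigma_P,\qquad \nu'(U_Q\wedge\pi'x)\le2N_P\sigma_Q. \tag{2}$$

Both bounds in (2) tend to $0$ as $\min P\to\infty$. Indeed, with $p=\max P$, they are at most $4/M_{\min P}$ and $4N_p/M_{p+1}$.

*Proof.* Put $q=\max Q$.

**Step 1.** *For every $m\ge\ell_P$ there is $y\in\mathfrak A$ such that $\pi y$ is $(P,m)$-large and $\nu'(U_Q\wedge\pi'y)\le2\sigma_Q$.*

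Let $S$ be the finite set of pairs $(k,a)$ with $k\in P$ and $s_k\subseteq a\in2^m$. For $(k,a)\in S$, condition $(*)$ says that all traps of $L$-levels in $(k,q]$ have bodies disjoint from $[a]$. Consequently
$$\varphi_{k+1,a}(1)=\varphi_{q+1,a}(1)\ge M_{q+1}. \tag{3}$$

Set $y_0=1\in\mathfrak A$ and play the $Q$-game in $\mathfrak B_{L'}$. When Player I names $m_i$, apply Lemma 2.2 to the following finitely many diffuse submeasures on $\mathfrak A$:
$$x\mapsto\varphi_{k+1,a}(\pi(y_{i-1}\wedge x))\qquad((k,a)\in S),$$
$$x\mapsto\varphi'_{j+1,b}(\pi'x)\qquad(j\in Q,\ s_j\subseteq b\in2^{m_i}).$$
Let $x_i$ be the resulting element. For the second group we obtain
$$\varphi'_{j+1,b}(\pi'x_i)\ge M_{j+1}/3>N_j.$$
So Player II may play $\pi'x_i$. Put $y_i=y_{i-1}\setminus x_i$. For the first group we obtain
$$\varphi_{k+1,a}(\pi y_i)\ge\tfrac13\varphi_{k+1,a}(\pi y_{i-1}).$$

After the $N_q$ rounds, let $y=y_{N_q}=1\setminus\bigvee_ix_i$. Lemma 3.4 gives $\nu'(U_Q\wedge\pi'y)\le2\sigma_Q$. By (3) and (1),
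$$\varphi_{k+1,a}(\pi y)\ge3^{-N_q}M_{q+1}>N_q\ge N_k$$
for all $(k,a)\in S$. This proves Step 1.

**Step 2.** Play the $P$-game in $\mathfrak B_L$. In round $i$, Player II plays $\pi y^{(i)}$, where $y^{(i)}$ is given by Step 1 for the integer just named. Put $x=\bigvee_{i\le N_P}y^{(i)}$. Lemma 3.4 gives the first inequality in (2). Summing the $N_P$ bounds from Step 1 gives the second. ∎

**Proof of Theorem A(1).** Let $\mathfrak A$ be an atomless complete subalgebra of $\mathfrak B_L$. By Lemma 2.1(c), the inclusion is diffuse. We apply Proposition 5.1 with $L'=L$ and with both homomorphisms equal to the inclusion.

Let $u,v\in2^\ell$, with $u$ lexicographically before $v$. For $n\in L$ with $n\ge\ell$, put
$$P=\{k:u\subseteq s_k\in2^n\},\qquad Q=\{k:v\subseteq s_k\in2^n\}.$$
Then $\max P<\min Q$, $U_P=[u]$ and $U_Q=[v]$. If $k\in P$ and $k<j\le\max Q$, then $s_j$ and $s_k$ are distinct sequences of length $n$. So $(*)$ holds.

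Given $\varepsilon>0$, a sufficiently large $n$ therefore yields $x_{uv}\in\mathfrak A$ with
$$\nu([u]\setminus x_{uv})<\varepsilon,\qquad\nu([v]\wedge x_{uv})<\varepsilon.$$
Setting $x_{vu}=1\setminus x_{uv}$ gives these inequalities for all ordered pairs of distinct elements of $2^\ell$. It follows that
$$\nu\Big([u]\mathbin{\triangle}\bigwedge_{v\in2^\ell\setminus\{u\}}x_{uv}\Big)\le2^{\ell+1}\varepsilon.$$

Since $\mathfrak A$ is metrically closed, it contains every cylinder. Hence it contains every clopen set, and so it equals $\mathfrak B_L$. ∎

**Proof of Theorem A(2).** By symmetry, assume that $L'\setminus L$ is infinite. Suppose $\theta:\mathfrak B_L|b\to\mathfrak B_{L'}|b'$ is an isomorphism, with $b,b'\ne0$. Let $\iota$ and $\iota'$ be the canonical maps of $\mathcal C$ into the two completions. Define homomorphisms on $\mathcal C$ by
$$\pi=\iota,\qquad\pi'(E)=\theta(\iota E\wedge b)\vee(\iota'E\setminus b').$$
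Both are diffuse, by Lemmas 3.3(a) and 2.1(b).

For $n'\in L'\setminus L$ above $\min L$, let $n$ be the largest element of $L$ below $n'$. Put
$$P=\{k:|s_k|=n\},\qquad Q=\{k:|s_k|=n'\}.$$
Since $L\cap(n,n']=\emptyset$, condition $(*)$ holds. Moreover $U_P=U_Q=2^\omega$, and $n\to\infty$ as $n'\to\infty$.

Proposition 5.1 therefore gives $E_i\in\mathcal C$ with $\nu(1\setminus\iota E_i)\to0$ and $\nu'(\pi'E_i)\to0$. By Lemma 2.1(b),
$$\nu'(b')\le\nu'(\theta(b\setminus\iota E_i))+\nu'(\pi'E_i)\longrightarrow0.$$
This contradicts $b'\neq0$. ∎

## 6. Proof of Corollary B

Write $\mathfrak B=\mathfrak B_L$. First, $\mathfrak B|b$ is simple for every $b\ne0$. Indeed, if $\mathfrak A$ is an atomless complete subalgebra of $\mathfrak B|b$, then $\{x:x\wedge b\in\mathfrak A\}$ is an atomless complete subalgebra of $\mathfrak B$.

**(1)** A nonidentity automorphism $\theta$ has some $b\ne0$ with $b\wedge\theta b=0$. Then $\{x\vee\theta x:x\le b\}$ is a proper atomless complete subalgebra of $\mathfrak B|(b\vee\theta b)$, which is impossible. So $\mathfrak B$ is rigid.

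The space $\mathfrak B\setminus\{0\}$ is Polish, and the order and incompatibility relations on it are closed. Thus the forcing is Borel. It is $\omega^\omega$-bounding by weak distributivity.

For a clopen $E$ with $\nu(E)>0$, any $n$ elements of the ball $\{x:\nu(x\triangle E)<\nu(E)/n\}$ have nonzero meet. These countably many balls cover $\mathfrak B\setminus\{0\}$. So the forcing is σ-$n$-linked.

**(2)** Let $G$ be generic, and let $g=\bigcup\{a:[a]\in G\}$. The cylinders completely generate the atomless algebra $\mathfrak B$. Hence $V[g]=V[G]\ne V$.

For a set of ordinals $X\in V[G]$, there is a complete subalgebra $\mathfrak A\in V$ with $V[X]=V[G\cap\mathfrak A]$ [7, Chapter 15]. Let $b$ be the complement of the supremum of the atoms of $\mathfrak A$. If $b\notin G$, then $G$ contains an atom of $\mathfrak A$, so $X\in V$. If $b\in G$, then simplicity gives $\mathfrak A|b=\mathfrak B|b$, so $V[X]=V[G]$.

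**(3)** Suppose $r\in2^\omega$ is Cohen or random over $V$. Its restriction $r_0$ to the even coordinates satisfies $V\subsetneq V[r_0]\subsetneq V[r]$. By (2), no such $r$ belongs to $V[G]$.

**(4)** Replace the members of $\mathcal K$ by their Boolean completions. Fix an almost disjoint family $\mathcal L$ of $2^{\aleph_0}$ infinite subsets of $\omega$.

For each $L\in\mathcal L$, the hypothesis gives $\mathfrak A_L\in\mathcal K$, a nonzero $b_L$, and a complete homomorphism $\mathfrak A_L\to\mathfrak B_L|b_L$. Let $a_L$ be the complement of the supremum of its kernel. Then $\mathfrak A_L|a_L$ is isomorphic to an atomless complete subalgebra of $\mathfrak B_L|b_L$, and hence to $\mathfrak B_L|b_L$ itself.

If $L\ne L'$ and $\mathfrak A_L=\mathfrak A_{L'}$, then Theorem A(2) implies $a_L\wedge a_{L'}=0$. By the ccc, each member of $\mathcal K$ is used for only countably many $L$. Therefore $|\mathcal K|\ge2^{\aleph_0}$. ∎

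## 7. Talagrand's algebra adds no random real

This section uses only Section 2 and Talagrand's theorem. We first recall his construction [16, §§3–4]; see also [12, §2].

Let $T=\prod_{i\ge1}\{1,\dots,2^i\}$. Let $\mathcal B_n$ be the algebra of sets depending on the coordinates $\le n$, and let $\mathcal A_n$ be its set of atoms. In particular $\mathcal A_0=\{T\}$. For $A\in\mathcal A_m$, the map $p_A:T\to A$ replaces the first $m$ coordinates by those prescribed by $A$.

Let $\varphi$ be a submeasure on the clopen sets, and let $I$ be a finite set of positive integers. A clopen set $X$ is *$(I,\varphi)$-thin* if, for all $i<j$ in $I$ and all $A\in\mathcal A_i$, there is $H\in\mathcal B_j$ with
$$H\subseteq A\setminus X\qquad\text{and}\qquad\varphi(p_A^{-1}H)\ge1.$$

A class $\mathcal W$ of triples $(X,I,w)$ defines a submeasure $\varphi_{\mathcal W}$. Its value at $E$ is the infimum of $\sum w$ over the finite subfamilies whose sets $X$ cover $E$. Put $\alpha_k=(k+5)^{-3}$, and fix rapidly increasing sequences of integers $\eta_k,\eta'_k$ for $k\ge1$.

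* $\mathcal D$ consists of the triples $(X,I,w)$ such that $X=\{z:z_i\ne t_i\text{ for all }i\in I\}$ for some $t\in T$, and, for some $k$, we have $1\le|I|\le\eta_k$ and $w=2^{-k}(\eta_k/|I|)^{\alpha_k}$.
* Put $\mathcal W_{p,p}=\mathcal D$. For $k=p-1,\dots,1$, put $\mathcal W_{k,p}=\mathcal W_{k+1,p}\cup\mathcal E_{k,p}$. Here $\mathcal E_{k,p}$ consists of the triples in which $X$ is $(I,\varphi_{\mathcal W_{k+1,p}})$-thin, $1\le|I|\le\eta'_k$, and $w=2^{-k}(\eta'_k/|I|)^{\alpha_k}$.
* Fix a nonprincipal ultrafilter $\mathcal U$. The class $\mathcal W$ consists of $\mathcal D$ together with the triples that, for some $k$, belong to $\mathcal E_{k,p}$ for $\mathcal U$-almost all $p$.

Talagrand proved that, for his choice of parameters, $\rho=\varphi_{\mathcal W}$ is nonzero and exhaustive. His algebra $\mathfrak T$ is the corresponding metric completion. The values of $\eta_k$ and $\eta'_k$ play no further role here.

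Let $\Gamma_m=\prod_{i\le m}\operatorname{Sym}(\{1,\dots,2^i\})$ act on the first $m$ coordinates, and let $\Gamma=\bigcup_m\Gamma_m$. We have $p_{gA}\circ g=g\circ p_A$ for $g\in\Gamma$. By downward induction, all the classes above are $\Gamma$-invariant. Hence $\Gamma$ acts on $\mathfrak T$ by $\rho$-preserving automorphisms.

Write $X^{(n)}$ for the smallest member of $\mathcal B_n$ containing $X$.

**Lemma 7.1.** *Let $(X,I,w)\in\mathcal W$, $0\le m<n$ and $A\in\mathcal A_m$. If $J=I\cap(m,n]$ is nonempty, then*
$$\rho\big(p_A^{-1}X^{(n)}\big)\le w\,|I|/|J|.$$

*Proof.* Put $X'=p_A^{-1}X^{(n)}$. If the triple lies in $\mathcal D$, then $X'\subseteq\{z:z_i\ne t_i\text{ for all }i\in J\}$. This set occurs in $\mathcal D$ with weight $w(|I|/|J|)^{\alpha_k}$, which suffices because $\alpha_k\le1$.

We next show that if $X$ is $(I,\varphi)$-thin, then $X'$ is $(J,\varphi)$-thin. Let $i<j$ be in $J$ and let $B\in\mathcal A_i$. Put $B'=p_A(B)\in\mathcal A_i$. Choose $H'\in\mathcal B_j$ with $H'\subseteq B'\setminus X$ and $\varphi(p_{B'}^{-1}H')\ge1$.

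Since $j\le n$, the set $H'$ misses $X^{(n)}$. Therefore $H=B\cap p_A^{-1}H'$ belongs to $\mathcal B_j$ and is contained in $B\setminus X'$. Also $p_A\circ p_B=p_{B'}$, so $p_B^{-1}H=p_{B'}^{-1}H'$. This proves that $X'$ is $(J,\varphi)$-thin.

Thus $(X,I,w)\in\mathcal E_{k,p}$ implies $(X',J,w(|I|/|J|)^{\alpha_k})\in\mathcal E_{k,p}$. This implication holds for every $p>k$, so it passes to the ultrafilter limit. ∎

The next estimate concerns a union of intersections, of the shape known as the tribes function of Ben-Or and Linial.

**Lemma 7.2.** *Let $\gamma>0$, $r\ge1$ and $0=n_0<n_1<\dots<n_{r^2}$. Suppose that for $1\le l\le r^2$ the set $C_l\in\mathcal B_{n_l}$ satisfies*
$$\rho(p_A^{-1}C_l)>\gamma\quad\text{for every }A\in\mathcal A_{n_{l-1}}.$$
*Then the set*
$$Z=\bigcup_{0\le e<r}\ \bigcap_{er<l\le(e+1)r}C_l$$
*satisfies $\rho(Z)\ge\gamma/4$.*

*Proof.* Suppose a finite $\mathcal F\subseteq\mathcal W$ of total weight $W<\gamma/4$ covers $Z$. Say that $(X,I,w)$ is *concentrated at $e$* if more than half of $I$ lies in $(n_{er},n_{(e+1)r}]$. A triple is concentrated at no more than one $e$. Fix $e$ such that the members of $\mathcal F$ concentrated at $e$ have total weight at most $W/r$.

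Choose $n^*$ larger than $n_{r^2}$ and larger than every element of every $I$ occurring in $\mathcal F$. Divide $(0,n^*]$ into the $r$ *middle* intervals $(n_{l-1},n_l]$, for $er<l\le(e+1)r$, and the two *outer* intervals $(0,n_{er}]$ and $(n_{(e+1)r},n^*]$. Omit the first outer interval if it is empty.

Assign each triple concentrated at $e$ to a middle interval containing at least $|I|/(2r)$ elements of $I$. Assign every other triple to an outer interval containing at least $|I|/4$ elements of $I$.

For one of these intervals $(m,n]$ and an atom $A\in\mathcal A_m$, let $Y_A$ be the union of the sets $p_A^{-1}X^{(n)}$ over the triples assigned to $(m,n]$. By Lemma 7.1,
$$\rho(Y_A)\le\max(2r\cdot W/r,\ 4W)<\gamma.$$

Now go through the intervals from left to right, starting with the atom $T$. Suppose we reach $(m,n]$ with an atom $A\in\mathcal A_m$. Put $C=C_l$ if this is the middle interval $(n_{l-1},n_l]$, and $C=T$ otherwise. In both cases $\rho(p_A^{-1}C)>\gamma$, since the hypothesis implies $\rho(T)>\gamma$.

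Choose $z\in p_A^{-1}C\setminus Y_A$. The atom of $\mathcal A_n$ containing $p_A(z)$ lies in $A\cap C$ and misses every $X$ assigned to $(m,n]$. Continue with this atom.

The final atom lies in $Z$ and misses every set of the cover, a contradiction. ∎

**Proof of Theorem C.** Let $(\mathfrak M,\lambda)$ be the Lebesgue measure algebra. If some $b\ne0$ in $\mathfrak T$ adds a random real, there is a complete homomorphism $\theta_0:\mathfrak M\to\mathfrak T|b$.

Put $c=\bigvee_{g\in\Gamma}gb$. This element is nonzero and $\Gamma$-invariant. Write $c$ as a supremum of pairwise disjoint elements $c_g\le gb$, for $g\in\Gamma$. Then
$$\theta(x)=\bigvee_{g\in\Gamma}\big(c_g\wedge g\theta_0(x)\big)$$
defines a complete homomorphism $\theta:\mathfrak M\to\mathfrak T|c$.

For $A\in\mathcal A_m$, define a submeasure on $\mathfrak T$ by
$$\psi_A(y)=\rho\Big(\bigvee_{g\in\Gamma_m}g(y\wedge A)\Big).$$
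It satisfies $\psi_A\le|\Gamma_m|\rho$ and $\psi_A(c)=\rho(c)$. For clopen $E$ we have $\psi_A(E)=\rho(p_A^{-1}E)$. By Lemma 2.1(b), each $\psi_A\circ\theta$ is a diffuse submeasure on $\mathfrak M$, with value $\rho(c)$ at $1$.

Put $\gamma=\rho(c)/4$ and fix $r\ge1$. Divide $1,\dots,r^2$ into $r$ consecutive blocks of length $r$. Starting with $n_0=0$, we choose $x_l\in\mathfrak M$, clopen sets $C_l$ and integers $n_l$ recursively.

At step $l$, let $y$ be the meet of the earlier $x_i$ in the same block, or $1$ if there are none. Apply Lemma 2.2 to the submeasures $x\mapsto\lambda(y\wedge x)$ and $\psi_A\circ\theta$, for $A\in\mathcal A_{n_{l-1}}$. This gives $x_l$ with
$$\lambda(y\wedge x_l)\le\tfrac23\lambda(y),\qquad \psi_A(\theta x_l)\ge\rho(c)/3>\gamma\quad(A\in\mathcal A_{n_{l-1}}).$$
Choose a clopen $C_l$ so close to $\theta x_l$ that $\rho(C_l\triangle\theta x_l)\le\gamma/(8r^2)$ and $\psi_A(C_l)>\gamma$ for all these $A$. Then choose $n_l>n_{l-1}$ with $C_l\in\mathcal B_{n_l}$.

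Finally put
$$z_r=\bigvee_{0\le e<r}\ \bigwedge_{er<l\le(e+1)r}x_l.$$
Then $\lambda(z_r)\le r(2/3)^r$, which tends to $0$ as $r\to\infty$. But Lemma 7.2 gives
$$\rho(\theta z_r)\ge\gamma/4-\gamma/8=\gamma/8$$
for every $r$. This contradicts Lemma 2.1(b). ∎

Since $\mathfrak T$ is $\omega^\omega$-bounding, it adds no Cohen real either. Theorem C therefore gives a second negative answer to Prikry's question.
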